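\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prp}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Corollary}[Thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}

\title{A Real-Frequency Spectral Representation for the Wave Equation
in Kerr-Type Geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study scalar waves outside a rotating black hole whose metric has Carter's
separable form with two free radial functions. Under explicit convexity
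conditions on these functions, every solution with smooth, compactly supported
Cauchy data is an absolutely convergent superposition of separated solutions with
real frequencies. The expansion extends to a unitary transform which diagonalizes
the Hamiltonian, and it implies local decay.

The conditions define an infinite-dimensional class of metrics and allow
degenerate horizons. They hold for all Kerr and Kerr--Newman black holes, including
the extreme ones. The proof does not use Whiting's transformation.
\end{abstract}

\tableofcontents

\section{Introduction}
Finster, Kamran, Smoller and Yau~\cite{FKSY1} represented scalar waves in the Kerr
geometry as superpositions of solutions of the separated ODEs. Their frequency
integral runs along a contour around the real axis and converges in
$L^2_{\rm loc}$. It may contain singular contributions from real frequencies, and
it relies on a theorem of Whiting~\cite{W} which depends on the exact algebraic
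form of the radial equation. In this paper we obtain an absolutely convergent
representation on the real axis, and we replace the algebraic input by differential
inequalities for the metric.

The main obstacle is superradiance. For frequencies between zero and the angular
frequency of the horizon, the fluxes through the two ends of space have opposite
signs, so that conservation laws do not exclude growing modes. Such modes can
really appear: Moschidis~\cite{M} produced them by compactly supported
modifications of the wave equation in Kerr. If the horizon is degenerate, a further
difficulty is that the radial equation changes its asymptotic type at the upper
end of the superradiant interval.

Much is known for the exact solutions. In non-extreme Kerr, a real-axis
representation and decay for each azimuthal mode were proved in~\cite{FKSY2}.
Quantitative mode stability is due to Shlapentokh-Rothman~\cite{SR}, and to
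Civin~\cite{Ci} for Kerr--Newman; see~\cite{PV} for a recent approach.
Dafermos, Rodnianski and Shlapentokh-Rothman~\cite{DRS1,DRS2} established decay
and a scattering theory for general solutions when $|a|<M$. In the extreme case,
Aretakis~\cite{A} proved decay for axisymmetric waves, and Teixeira da
Costa~\cite{T} proved mode stability away from the two ends of the superradiant
interval. The analysis of azimuthal modes by Gajic~\cite{G} assumes an integrated
decay estimate. Fang, Giorgi and Wan~\cite{FGW} proved decay without symmetry for
slowly rotating extreme Kerr--Newman. For extreme Kerr this is listed as open
in~\cite{H2}.

The work closest in method is Hintz's proof of mode stability for non-extreme
Kerr--de~Sitter~\cite{H1}. He cuts the radial interval at the zero of the function
$K$ defined below, and shows that the two outgoing conditions force incompatible
signs on $\re(\overline R R')$ there. We use this strategy too. His multipliers
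are built from polynomial inequalities in the Kerr--de~Sitter parameters. Ours is
the reciprocal radial momentum, and its only relevant property is convexity.

Our method is as follows. The convexity gives a monotonicity formula and bounds at
superradiant frequencies. We then pass to a finite box with outgoing boundary
conditions and to finitely many angular modes. There a winding number argument
excludes growing modes, and the minimum principle shows that the resolvent is a
difference of two Herglotz functions. This property survives the removal of the box,
so that the jump of the resolvent across the real axis is a measure. Finally we
compute this measure by separating variables. No information on trapped null
geodesics and no near-horizon matching are needed.

To state the result, consider for $r>r_1$ the metric
\begin{equation}\label{metric}
\frac{\Delta}{U}\,(dt-a\sin^2\vartheta\,d\varphi)^2
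-U\Big(\frac{dr^2}{\Delta}+d\vartheta^2\Big)
-\frac{\sin^2\vartheta}{U}\,(a\,dt-X\,d\varphi)^2,
\qquad U=X-a^2\sin^2\vartheta ,
\end{equation}
where $a\in\R$ and $X,\Delta\in C^\infty([r_1,\infty))$. Metrics of this kind go
back to Carter~\cite{C} and serve as a standard model for deviations from
Kerr~\cite{KSZ}. The Kerr metric has $X=r^2+a^2$ and $\Delta=r^2-2Mr+a^2$. We set
\[ X_1=X(r_1),\qquad \Omega=\frac a{X_1},\qquad G=\frac{\Delta}{(X-X_1)^2}, \]
denote $r$-derivatives by primes, and assume:
\begin{description}
\item[(H0)] $\Delta(r_1)=0$, $X_1>a^2$, $X'>0$, and $0<\Delta\le X$ for $r>r_1$.
Moreover $X''$ is bounded, and $X/r^2\to1$, $\Delta/r^2\to1$ as $r\to\infty$.
\item[(H1)] $X$ and $\Delta^2$ are convex.
\item[(H2)] $X'G$ is non-increasing and $G^2$ is convex.
\end{description}
Here (H0) describes an asymptotically flat black hole with non-negative mass
function. The horizon may be degenerate.

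Multiplied by $U$, the wave operator is
\[ \square=-\partial_r\Delta\partial_r+\frac1\Delta(X\partial_t+a\partial_\varphi)^2
-\frac1{\sin\vartheta}\partial_\vartheta\sin\vartheta\,\partial_\vartheta
-\frac1{\sin^2\vartheta}(a\sin^2\vartheta\,\partial_t+\partial_\varphi)^2 . \]
Put $\sigma=X^2/\Delta-a^2\sin^2\vartheta$ and $b=a(X/\Delta-1)$. The charge
\[ \Q(\Phi,\tilde\Phi)=i\int_{t={\rm const}}
\Big\{\sigma\big(\overline{\tilde\Phi}\,\partial_t\Phi
-\Phi\,\partial_t\overline{\tilde\Phi}\big)
+2b\,\overline{\tilde\Phi}\,\partial_\varphi\Phi\Big\}\,dr\,dS \]
is a conserved, indefinite Hermitian form on solutions, one of which has compactly
supported data. Here $dS$ is the measure on the unit sphere.

For $k\in\Z$ let $L^2_k(S^2)$ be the space of functions proportional to
$e^{ik\varphi}$. On this space consider the angular operator
\[ \A_\omega=-\Delta_{S^2}+a^2\omega^2\sin^2\vartheta-2ak\omega . \]
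For real $\omega$ it has an orthonormal eigenbasis $(\Theta_n)_{n\ge0}$ with
eigenvalues $\lambda_n(\omega)$. The function $e^{-i\omega t}R(r)\Theta_n$ solves
the wave equation if, for $\lambda=\lambda_n(\omega)$,
\begin{equation}\label{ode}
R_{ss}+PR=0,\qquad P=K^2-\lambda\Delta,\qquad K=\omega X-ak,\qquad
ds=\frac{dr}\Delta .
\end{equation}
For real $\omega\notin\{0,k\Omega\}$ let $R_-$ and $R_+$ be the solutions with
\[ |K|\,|R_\pm|^2\to1,\qquad \frac{\partial_sR_\pm}{KR_\pm}\to\pm i \]
as $r\to r_1$ and $r\to\infty$, respectively. They are unique up to a phase. Let
$w=R_+\partial_sR_--R_-\partial_sR_+$ be their Wronskian, and set
\[ \psi^\pm_{\omega kn}=\frac{R_\pm\,\Theta_n}{\sqrt\pi\,w},\qquad
\Phi^\pm_{\omega kn}=e^{-i\omega t}\psi^\pm_{\omega kn},\qquad
\epsilon_-=\sgn\omega,\qquad \epsilon_+=\sgn(\omega-k\Omega). \]

\begin{Thm}\label{main}
Assume {\rm (H0)--(H2)}. Then $w\ne0$ for all $k,n$ and all real
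$\omega\notin\{0,k\Omega\}$. For a solution of $\square\Phi=0$ with Cauchy data in
$C_0^\infty((r_1,\infty)\times S^2)^2$, let
$c^\pm_{kn}(\omega)=\Q(\Phi,\Phi^\pm_{\omega kn})$.
\begin{description}
\item[(i)] The solution has the representation
\begin{equation}\label{rep}
\Phi=\sum_{k\in\Z}\,\sum_{n\ge0}\,\sum_\pm\int_{-\infty}^\infty
\epsilon_\pm\,c^\pm_{kn}(\omega)\,\Phi^\pm_{\omega kn}\,d\omega .
\end{equation}
The sums and the integral converge absolutely with all derivatives, uniformly for
$t\in\R$ and $r$ in compact subsets of $(r_1,\infty)$.
\item[(ii)] For two such solutions,
$\Q(\Phi,\tilde\Phi)=\sum_{k,n,\pm}\int\epsilon_\pm\,c^\pm_{kn}\,
\overline{\tilde c^\pm_{kn}}\,d\omega$. The map $\Phi\mapsto c$ is injective and has
dense range in $L^2(\R;\ell^2)$. The form
\[ (\Phi,\tilde\Phi)=\sum_{k,n,\pm}\int c^\pm_{kn}\,\overline{\tilde c^\pm_{kn}}\,d\omega \]
is a positive definite, conserved scalar product. With respect to it, the Hamiltonian
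$i\partial_t$ is essentially selfadjoint and has purely absolutely continuous
spectrum $\R$.
\item[(iii)] As $t\to\pm\infty$, $\Phi$ and all its derivatives tend to zero,
locally uniformly in $(r_1,\infty)\times S^2$.
\end{description}
\end{Thm}

Thus the separated solutions with real frequency are complete and free of
redundancy, and neither end of the superradiant interval contributes a singular
term. The scalar product in (ii) is defined through the expansion, so it does not
conflict with the absence of a positive conserved density discussed
in~\cite{FKSY1}.

By Lemma~\ref{examples}, the theorem applies whenever (H0) holds, $r_1>0$,
$X-r^2$ is constant, and $\Delta''$ is convex and non-increasing. This covers, for
every spin up to and including the extreme one:
\begin{itemize}
\item Kerr, Kerr--Newman and, after a translation of $r$, Kerr--Sen;
\item $X=r^2+a^2$ and $\Delta=r^2-2Mr+a^2+\sum_{j=0}^Nd_jr^{-j}$ with arbitrary
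$d_j\ge0$, provided that $\Delta$ has a positive zero;
\item the rotating Bardeen and Hayward metrics, if the ratio of the core radius
$\ell$ to $r_1$ is below an absolute constant. Indeed, for these metrics
$\Delta''-2$ equals $6M\ell^2r^{-3}(1+O(\ell^2/r^2))$ and
$12M\ell^3r^{-4}(1+O(\ell^3/r^3))$, respectively, and the expansions can be
differentiated.
\end{itemize}
For Kerr with $|a|\le M$ all inequalities are strict in $r>r_1$. Hence the theorem
also covers all $C^2$-small smooth perturbations of $X$ and $\Delta$ supported in a
given compact subset of $(r_1,\infty)$.

We do not claim that (H1) and (H2) are necessary. We also obtain no decay rate, no
estimate on the horizon, and no comparison of $(\cdot,\cdot)$ with an energy norm.
In these respects~\cite{DRS1,DRS2} say more about non-extreme Kerr.

\section{Preliminaries}\label{sec2}
Throughout, $I\subset(r_1,\infty)$ is a compact interval, and $\la\cdot,\cdot\ra$ and
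$\|\cdot\|$ refer to $L^2(dr\,dS)$, or to $L^2(dr)$ or $L^2(dS)$ for functions of $r$
or of the angles alone. Scalar products are linear in the first argument. Constants
$c,C>0$ depend only on the metric and on $I$. By reflecting $\varphi$ and taking
complex conjugates, we may assume $a\ge0$ and $k\ge0$.

\begin{Lemma}\label{examples}
Suppose that {\rm (H0)} holds, $r_1>0$, $X-r^2$ is constant, and $\Delta''$ is
convex and non-increasing. Then {\rm (H1)} and {\rm (H2)} hold.
\end{Lemma}
\begin{proof}
Since $\Delta/r^2\to1$, we have $\Delta''\ge2$. Thus $\Delta$ is increasing and
convex, and so is $\Delta^2$. By Taylor's formula,
\[ \frac{\Delta}{(r-r_1)^2}=\frac{\Delta'(r_1)}{r-r_1}
+\int_0^1(1-\tau)\,\Delta''\big(r_1+\tau(r-r_1)\big)\,d\tau \]
is positive, convex and non-increasing. These three properties are preserved under
products. We obtain $G$ by multiplying by $(r+r_1)^{-2}$, and $X'G$ by multiplying
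by the decreasing function $2r(r+r_1)^{-2}$.
\end{proof}

From now on we assume (H0)--(H2). The function $\Delta^2$ is convex and vanishes at
$r_1$, and $G^2$ is convex and tends to zero at infinity. Hence $\Delta'>0$ and $G'<0$
for $r>r_1$. Also $X',\Delta'=O(r)$, and $\sigma\ge(1-a^2/X_1)X^2/\Delta$.

Along a causal curve, $e=\dot t-a\sin^2\vartheta\,\dot\varphi$ satisfies
$U|\dot r|\le\Delta|e|$ and $U|\dot t|\ge(X-a\sqrt\Delta)|e|$. Thus the tortoise
coordinate $r_*=\int X\,ds$, which ranges over $\R$, satisfies $|dr_*/dt|\le C$. The
slices $t={\rm const}$ are therefore Cauchy surfaces, and the Cauchy problem is well
posed with finite propagation speed~\cite{BGP}.

We next fix $k$ and replace $\partial_t$ by $-i\omega$. Then $\square$ becomes
\[ L(\omega)=-\partial_r\Delta\partial_r-\frac{K^2}\Delta+\A_\omega
=L_*-\sigma(\omega-V)^2,\qquad
V=\frac{ak(X-\Delta)}{X^2-a^2\Delta\sin^2\vartheta}. \]
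By (H0), $0\le V\le ak/X\le k\Omega$. The operator $L_*$ does not depend on $\omega$.
It is the sum of
$-\partial_r\Delta\partial_r-(\sin\vartheta)^{-1}\partial_\vartheta\sin\vartheta\,\partial_\vartheta$
and a potential. Evaluating at $\omega=ak/X$ shows that this potential is
non-negative. For $\omega_c\in\R$ one computes
\begin{equation}\label{semi}
-\im\big((\bar\omega-\omega_c)\la L(\omega)u,u\ra\big)=\im\omega\,
\Big(\la L_*u,u\ra+\int\sigma\big(|\omega-\omega_c|^2-(V-\omega_c)^2\big)|u|^2\Big).
\end{equation}
This is the identity behind Howard's semicircle theorem~\cite{Ho}.

Let $\HH$ be the space of $k$-modes for which
$\|u\|_\HH^2=\int\sigma|u|^2+\Delta|u_r|^2+|\nabla_{S^2}u|^2$ is finite. Cutoffs in
$r_*$ show that $C_0^\infty$ is dense in $\HH$. For $\omega_c=0$, the bracket in
\eqref{semi} equals $\la L(0)u,u\ra+|\omega|^2\int\sigma|u|^2$. It dominates
$\|u\|_\HH^2$ if $|\omega|\ge\rho_k:=C_0(1+k)$ with $C_0$ large. By the Lax--Milgram
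lemma, $L(\omega)^{-1}$ then exists for $\im\omega\ne0$ and is holomorphic, and for
$f$ supported in $I\times S^2$,
\begin{equation}\label{LM}
\|L(\omega)^{-1}f\|_\HH\le C\,\frac{|\omega|}{|\im\omega|}\,\|f\|
\qquad(|\omega|\ge\rho_k).
\end{equation}

We need only elementary facts about the angular operator; compare~\cite{FS} for finer
results. For a smooth unit vector $\Theta\in L^2_k(S^2)$ put
\[ \lambda_\Theta(\omega)=\la\A_\omega\Theta,\Theta\ra=\int|\partial_\vartheta\Theta|^2
+\Big(\frac k{\sin\vartheta}-a\omega\sin\vartheta\Big)^2|\Theta|^2\,dS . \]
Every eigenvalue of $\A_\omega$, or of a compression of $\A_\omega$, has this form,
also for complex $\omega$. If $k\ge1$, then $\lambda_\Theta>0$ on $\R$, and
\begin{equation}\label{lambda}
\lambda_\Theta(\omega)\ge\kappa k^2\quad\text{for }0\le\omega\le k\Omega,
\qquad\kappa=(1-a^2/X_1)^2 .
\end{equation}
For real $\omega$ the eigenvalues $\lambda_n$ are simple, because the solution which is
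regular at a pole is unique up to a factor. So $\lambda_n$ and the projector $Q_n$ onto
$\Theta_n$ extend holomorphically to a neighborhood
$\mathcal U_n=\{|\im\omega|<\delta_n(\re\omega)\}$ of $\R$, with $\delta_n>0$
continuous~\cite[Chapter~VII]{K}.

For $\omega$ in a bounded subset of $\C$, the operator $\A_\omega-\A_0$ is bounded. The
line $\re z=l^2$ has distance at least $l$ from the spectrum of $\A_0$. For large $l$ let
$\Pi_l(\omega)$ be the Riesz projector for the spectrum to the left of this line.
Integrating the resolvent identity along the line gives
$\|\Pi_l(\omega)-\Pi_l(0)\|=O(1/l)$. Hence
\begin{equation}\label{Pi}
\Pi_l(\omega)\to1\quad\text{strongly, locally uniformly in }\omega\in\C .
\end{equation}
Near the real axis, $\Pi_l=\sum_{n<l-k}Q_n$.

We turn to the radial equation with $\im\omega\ge0$ and $\lambda\in\C$. The function
\[ |\lambda/K|+\big|K^{-1/2}\big(\Delta(K^{-1/2})'\big)'\big| \]
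is integrable in $r$ near $\infty$ if $\omega\ne0$, and near $r_1$ if $\omega\ne k\Omega$.
Moreover $\im K\ge0$, and $K_s/K^2\to0$ at these ends. The Liouville--Green
theorem~\cite[Chapter~6]{O} therefore gives solutions with
\[ R_\pm=K^{-1/2}\,e^{\pm i\int K\,ds}\,(1+o(1)),\qquad
\partial_sR_\pm=\pm iKR_\pm\,(1+o(1)) \]
at the respective ends. They are continuous in $(\omega,\lambda)$ and holomorphic for
$\im\omega>0$. In the latter case $R_\pm$ decays exponentially in $r_*$ at its end, while
independent solutions grow exponentially. If $w\neq0$, the Green's function of
$-\partial_r\Delta\partial_r-K^2/\Delta+\lambda$ is
\[ g(r,r')=w^{-1}\,R_-(\min(r,r'))\,R_+(\max(r,r')) . \]

For real $\omega$ and $\lambda$, the fluxes $J_\pm=\pm\im(\overline{R_\pm}\,\partial_sR_\pm)$
are constant, and $J_+=\epsilon_-$, $J_-=\epsilon_+$. If they have the same sign, then $R_+$
and $R_-$ cannot be proportional, so $w\ne0$. Integration by parts and the symmetry of $g$
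give, for compactly supported $f$,
\begin{equation}\label{flux}
\im\la gf,f\ra=|w|^{-2}\big(J_+|\la f,R_-\ra|^2+J_-|\la f,R_+\ra|^2\big).
\end{equation}

\section{Estimates at Superradiant Frequencies}\label{sec3}
In this section $ak>0$, $0<\omega<k\Omega$ and $\lambda>0$. Then $K=\omega(X-X_0)$, where
$X_0=X(r_0)$ for a unique $r_0>r_1$. The next lemma is the main use of (H1) and (H2).

\begin{Lemma}\label{convex}
The set $\{P\le0\}$ is a compact interval $[r_2,r_3]$ containing $r_0$ in its interior.
The function $q=P^{-1/2}$ satisfies
\[ q_{ss}\ge0,\ q_s>0\quad\text{on }(r_1,r_2),\qquad
q_{ss}\ge0,\ q_s<0\quad\text{on }(r_3,\infty). \]
\end{Lemma}
\begin{proof}
Let $G_0=\Delta/(X-X_0)^2$. On $(r_1,r_0)$ the functions $\Delta^2$ and $(X_0-X)^{-1}$ are
positive, increasing and convex. Hence there $G_0^2$ is convex, $X'G_0$ is increasing, and
$G_0'/G_0\ge\Delta'/\Delta>0$.

On $(r_0,\infty)$ we have $G_0=G\zeta^2$ with $\zeta=1+(X_0-X_1)/(X-X_0)$. The function
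$\zeta$ is positive and decreasing. It is convex because
$X'/(X-X_0)^2=X'G\,\zeta^2/\Delta$ is decreasing. Hence there $G_0^2$ is convex, $X'G_0$
is decreasing, and $G_0'/G_0\le G'/G<0$.

Since $G_0$ tends to $\infty$ at $r_0$ and to $0$ at both ends, the set
$\{P\le0\}=\{\lambda G_0\ge\omega^2\}$ is as claimed. Outside it, write $q=\xi\eta$ with
$\xi=1/|K|$ and $\eta=(1-\lambda G_0/\omega^2)^{-1/2}$. Then
\[ \xi_s=-\sgn(K)\,\frac{X'G_0}\omega,\qquad
\xi^2\eta_s=\frac\lambda{4\omega^4}\,\eta^3\,(G_0^2)' . \]
Both expressions have the sign claimed for $q_s$. Both are non-decreasing; for the second
we use that $\eta'$ and $(G_0^2)'$ have the same sign. Finally,
$q_{ss}=\xi_{ss}\eta+\xi^{-1}(\xi^2\eta_s)_s\ge0$.
\end{proof}

We first work in a finite box $[r_L,r_R]\subset(r_1,\infty)$. Put $p=\sgn(K)\sqrt P$ where
$P>0$, and $p=i\sqrt{-P}$ where $P\le0$. In the box, $R_\pm$ denote non-trivial solutions
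of \eqref{ode} with the outgoing boundary conditions
\begin{equation}\label{bc}
\partial_sR_-=-ipR_-\ \text{ at }r_L,\qquad \partial_sR_+=ipR_+\ \text{ at }r_R .
\end{equation}
We write $y_\pm=\re(\overline{R_\pm}\,\partial_sR_\pm)$ and $m_\pm=\partial_sR_\pm/R_\pm$.
The following monotonicity formula is in the tradition of the Sonin--P\'olya
theorem~\cite[Section~7.31]{Sz} and of~\cite{Ha}.

\begin{Lemma}\label{sign}
Suppose that $r_L\le r_0\le r_R$. Then, inside the box, $y_-\ge0$ for $r\le r_3$ and
$y_+\le0$ for $r\ge r_2$. In particular, $R_\mp$ has no zeros in the respective region.
\end{Lemma}
\begin{proof}
For a solution $R$, let $y=\re(\overline RR_s)$, so that $y_s=|R_s|^2-P|R|^2$. Where $P>0$,
define
\[ \mathcal E=|R_s|^2+P|R|^2,\qquad
N=q\,\big|R_s-i\sqrt PR\big|^2=q\,\mathcal E-2\im(\overline RR_s). \]
From $\mathcal E_s=P_s|R|^2$ and $qP_s=-2q_sP$ we get $N_s=q_sy_s$. Therefore
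\begin{equation}\label{mono}
\partial_s\Big(y-\frac N{q_s}\Big)=\frac{q_{ss}}{q_s^2}\,N\ \ge\ 0 .
\end{equation}
If $r_L<r_2$, then $K(r_L)<0$, so that $y_-$ and $N$ vanish at $r_L$. Thus
$y_-\ge N/q_s\ge0$ on $[r_L,r_2)$. If $r_L\ge r_2$, then $y_-(r_L)\ge0$ by \eqref{bc}. On
$[r_2,r_3]$ the function $y_-$ is increasing. This proves the first claim. In the same way,
integrating backwards from $r_R$ gives
\begin{equation}\label{outer}
y_+\le N/q_s\le0\qquad\text{on }(r_3,r_R],
\end{equation}
and the second claim follows. For the last statement use $\partial_s|R|^2=2y$.
\end{proof}

\begin{Prp}\label{bound}
For every $I$ there is a compact interval $I'\supset I$ with the following property. Let
$\lambda\ge\kappa k^2$, let the box contain $I'$, and let $r_L<r_2$ and $r_3<r_R$. Normalize
the solutions by $J_+=1=-J_-$. Then
\[ |w|\ge2\sinh(ck),\qquad |R_\pm/w|^2\le Ck\quad\text{on }I . \]
The same bounds hold in infinite volume.
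\end{Prp}
\begin{proof}
With $v_\pm=|R_\pm|^{-2}$ and $\mu=|m_--m_+|$ we have $m_\pm=v_\pm(y_\pm+i)$ and
$|w|^2=\mu^2/(v_+v_-)$. On $[r_2,r_3]$,
\[ \partial_sy_\pm\ge2\sqrt{|P|}\,|R_\pm|\,|\partial_sR_\pm|=2\sqrt{|P|}\sqrt{1+y_\pm^2}\,. \]
Let $D$ be the integral of $\sqrt{|P|}\,ds$ over $[r_2,r_3]$. By Lemma~\ref{sign}, at the
point which divides this integral in half we have $y_-\ge\sinh D$ and $y_+\le-\sinh D$. Hence
$|w|\ge2\sinh D$.

On $[r_0,r_3]$ the function $\tau=K/\sqrt{\lambda\Delta}$ increases from $0$ to $1$, and
$\tau'\le\omega X'/\sqrt{\lambda\Delta}$. Thus
\[ D\ge\frac{\lambda}{\omega X'(r_3)}\int_0^1\sqrt{1-\tau^2}\,d\tau . \]
At $r_3$ we have $K=\sqrt{\lambda\Delta}\le\sqrt{\lambda X}$. So $z=\omega\sqrt{X(r_3)}$
satisfies $z^2=\omega(K+ak)\le z\sqrt\lambda+k^2$, which gives $z\le C\sqrt\lambda$. Since
$X'\le C\sqrt X$, we conclude that $D\ge c\sqrt\lambda\ge ck$.

It follows that $\mu^2\ge c\,v_+v_-$. Together with $\mu\ge|v_+-v_-|$ this gives
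$v_\pm\le C\mu$, and so $|R_\pm/w|^2=v_\mp/\mu^2\le C/\mu$. It thus suffices to show at each
$r\in I$ that $|R_-|^2\le Ck$, or $|R_+|^2\le Ck$, or $\mu\ge c$. We distinguish three cases.
The auxiliary points and intervals used below lie in a fixed compact interval, which we take
as $I'$.

\emph{Case $r\le r_2$.} Fix $\hat r\in(r_1,\min I)$. Since
$K(\hat r)^2\ge K(r)^2\ge\lambda\Delta(\min I)$, we have $P(\hat r)\ge ck^2$. The energy
$\mathcal E$ of $R_-$ decreases on $[r_L,r_2]$ because $P$ does. Therefore
$\mathcal E\le2\sqrt{P(r_L)}\le2ak$. It follows that $|R_-(\hat r)|^2\le C$ and that
$|\partial_sR_-|^2\le Ck$ on $[\hat r,r]$. Integration gives $|R_-(r)|^2\le Ck$.

\emph{Case $r\ge r_3$.} Now $\omega X(r)\ge\sqrt{\lambda\Delta(r)}$. Hence $\omega\ge ck$ and
$\lambda\le C\omega^2$, and also $X_0\le C$. So $q(r')\le C/r'^2$ for all $r'$ beyond a fixed
radius. By convexity,
\[ |q_s(2r')|\le\frac{q(r')}{s(2r')-s(r')}\le\frac C{r'} . \]
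We can thus fix $\hat r>\max I$, independent of $\omega,k,\lambda$, with $|q_s(\hat r)|\le1$.
At this point \eqref{outer} gives, for $R_+$,
\[ q\,\mathcal E-2=N\le|y_+|\le\tfrac12\,q\,\mathcal E , \]
and so $q\,\mathcal E\le4$. Hence $|R_+(\hat r)|^2\le C$ and $\mathcal E(\hat r)\le Ck$. Since
$\mathcal E$ increases on $[r_3,r_R]$, integration again gives $|R_+(r)|^2\le Ck$.

\emph{Case $r_2\le r\le r_3$.} We claim that, for a small fixed $\delta>0$, there is an interval
$I_0\subset[r_2,r_3]$ of length $\delta$ with endpoint $r$ such that $-P\ge c$ on half of $I_0$.
If $|r-r_0|\le\delta$, take $I_0=[r-\delta,r]$; there $|K|\le Ck\delta$ and $\lambda\Delta\ge ck^2$.
Otherwise take $I_0$ between $r$ and $r_0$. The claim then follows from
$-P=\lambda\Delta\,(1-\omega^2/(\lambda G_0))$, from $\lambda G_0(r)\ge\omega^2$, and from the bound
$|G_0'/G_0|\ge c$ in the proof of Lemma~\ref{convex}. If $I_0$ lies to the left of $r$, then
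Lemma~\ref{sign} and the one-dimensional Sobolev inequality give
\[ y_-(r)\ge\int_{I_0}\big(|\partial_sR_-|^2+|P||R_-|^2\big)\,ds\ge c\,|R_-(r)|^2 . \]
Thus $\re m_-\ge c$, while $\re m_+\le0$. If $I_0$ lies to the right, we argue in the same way with
$R_+$. In both cases $\mu\ge c$.

Finally let $r_L\to r_1$ and $r_R\to\infty$. Expand each box solution in terms of the corresponding
solution of Section~\ref{sec2} and its complex conjugate. Since $p/K\to1$ at the ends, the
coefficient of the conjugate tends to zero. So the box solutions converge up to phases, and the
bounds carry over.
\end{proof}

\section{Spectral Properties in a Finite Box}\label{sec4}
We keep the assumption $ak>0$ and now allow all $\omega$ with $\im\omega\ge0$. Let
$\V\subset L^2_k(S^2)$ be a finite-dimensional space of smooth functions. For a unit vector
$\Theta\in\V$,
\[ P_\Theta:=K^2-\Delta\lambda_\Theta(\omega)=\alpha\,(\omega-\omega_-)(\omega-\omega_+),\qquad
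\alpha=X^2-a^2\Delta\int\sin^2\vartheta\,|\Theta|^2\,dS>0 . \]
Since $P_\Theta<0$ at $\omega=ak/X$, the roots are real and satisfy $\omega_-<ak/X<\omega_+$.
Their mean is $V_\Theta=ak(X-\Delta)/\alpha\in[0,k\Omega]$. Both roots tend to $k\Omega$ as
$r\to r_1$ and to $0$ as $r\to\infty$, uniformly in $\Theta$. We call a box \emph{large} if it
contains $I'$ and if, for all unit vectors $\Theta\in\V$,
\begin{equation}\label{large}
\omega_+(r_R)<\tfrac13k\Omega,\qquad \omega_-(r_L)>\tfrac23k\Omega .
\end{equation}

We regard $X$ and $\Delta$ as functions of $s$ and continue them from the box to all $s\in\R$ by
constants. With principal branches, the function
$p=\sqrt\alpha\,\sqrt{\omega-\omega_-}\sqrt{\omega-\omega_+}$ is continuous for $\im\omega\ge0$.
On the real axis it agrees with the function $p$ of Section~\ref{sec3}, and $\im p>0$ for
$\im\omega>0$. Define $R_\pm$ by \eqref{bc} and $R_-(r_L)=1=R_+(r_R)$. For $\im\omega>0$ these
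solutions are holomorphic in $\omega$ and decay exponentially as $s\to\pm\infty$, respectively.
For real $\omega$, \eqref{large} implies
\begin{equation}\label{Jsign}
J_+>0\ \text{ if }\omega\ge\tfrac13k\Omega,\qquad J_-<0\ \text{ if }\omega\le\tfrac23k\Omega .
\end{equation}

\begin{Lemma}\label{winding}
In a large box, the Wronskian for the potential $P_\Theta$ has no zeros in $\{\im\omega\ge0\}$.
\end{Lemma}
\begin{proof}
Let $\Gamma$ be the boundary of the upper half disk of radius $\rho>k\Omega$ around $0$. We
construct a continuous function $r(\omega)\in[r_L,r_R]$ on $\Gamma$ such that
\begin{equation}\label{good}
R_-\ne0\ \text{on }[r_L,r(\omega)],\qquad R_+\ne0\ \text{on }[r(\omega),r_R],\qquad
(m_--m_+)(r(\omega))\notin(-\infty,0].
\end{equation}

For $ak/X(r_R)\le\omega\le ak/X(r_L)$ let $r(\omega)=r_0$. Then \eqref{good} follows from
Lemma~\ref{sign}. Indeed $\re(m_--m_+)>0$, because $y_\pm$ increase strictly near $r_0$.

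For $\omega>ak/X(r_L)$ let $r(\omega)=r_L$. By \eqref{Jsign}, $R_+$ has no zeros and $\im m_+>0$.
Also $\im m_-(r_L)=-\re p\le0$, since $K(r_L)>0$. So $\im(m_--m_+)<0$. For $\omega<ak/X(r_R)$ let
$r(\omega)=r_R$. Now $J_-<0$, and we find in the same way that $\im(m_--m_+)>0$.

On the arc we extend $r(\omega)$ continuously in any way. There $|\omega|>V_\Theta\ge0$, so that, as
in \eqref{semi},
\[ \im(\bar\omega P_\Theta)=\alpha\im\omega\,
\big(\tfrac14(\omega_+-\omega_-)^2+|\omega|^2-V_\Theta^2\big)>0 . \]
Integrating $\partial_s(\overline RR_s)=|R_s|^2-P_\Theta|R|^2$ from $\pm\infty$ gives
$\pm\im(\bar\omega\,\overline{R_\pm}\,\partial_sR_\pm)>0$ everywhere. Thus $R_\pm$ have no zeros and
$\im(\bar\omega(m_--m_+))<0$. This implies \eqref{good}.

Now evaluate $w=R_-R_+(m_--m_+)$ at $r(\omega)$. By \eqref{good}, no factor vanishes on $\Gamma$, and
the last factor has winding number zero. Contracting $r(\omega)$ to $r_L$ deforms the first factor to
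the constant $1$ without creating zeros. The second factor is treated likewise with $r_R$. Hence $w$
has winding number zero on $\Gamma$. As $\rho$ is arbitrary, the argument principle gives the result.
\end{proof}

Let $L^\V(\omega)$ be the operator $L(\omega)$ on $s\in\R$, with the continued coefficients and with
$\A_\omega$ compressed to $\V$. It acts on $\V$-valued functions, and we use the measure $dr=\Delta\,ds$.

\begin{Prp}\label{box}
In a large box, $L^\V(\omega)$ is invertible for $\im\omega>0$. For $f\in L^2(I;\V)$ and
$\omega_c\in\{\frac13k\Omega,\frac23k\Omega\}$, the function
$F^\V(\omega)=\la L^\V(\omega)^{-1}f,f\ra$ satisfies
\[ \im\big((\omega-\omega_c)F^\V(\omega)\big)\ge-Ck^2\|f\|^2\qquad\text{for }\im\omega>0, \]
where $C$ does not depend on $k$, on $\V$ or on the box.
\end{Prp}
\begin{proof}
For fixed $\omega$, bring the compression of $\A_\omega$ into triangular form. Each diagonal entry
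equals $\lambda_\Theta(\omega)$ for a unit vector $\Theta\in\V$. By Lemma~\ref{winding}, the
corresponding scalar operators have exponentially decaying Green's functions. Thus $L^\V(\omega)$
is invertible, and $F^\V$ is holomorphic.

The compression is Hermitian for real $\omega$. By Rellich's theorem~\cite[Section~II.6]{K} it is
therefore diagonalizable near the real axis, with holomorphic eigenvalues and projectors. The scalar
Green's functions are jointly continuous in $\Theta$ and $\omega$ for $\im\omega\ge0$, again by
Lemma~\ref{winding}. So $F^\V$ is continuous up to the real axis. There
$F^\V=\sum_j\la g_jf_j,f_j\ra$, where $f_j$ are the components of $f$ in an orthonormal eigenbasis.

Formula \eqref{flux} holds for each $g_j$. By \eqref{Jsign}, we have
$(\omega-\omega_c)\im\la g_jf_j,f_j\ra\ge0$ unless $J_+>0>J_-$. In this exceptional case $P>0$ at both
ends of the box and $K(r_L)<0<K(r_R)$. Then \eqref{lambda} and Proposition~\ref{bound} apply and give
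$|\im\la g_jf_j,f_j\ra|\le Ck\|f_j\|^2$, while $|\omega-\omega_c|\le k\Omega$. This proves the
inequality on the real axis.

If $|\omega-\omega_c|>k\Omega$, then \eqref{semi}, applied to $u=L^\V(\omega)^{-1}f$, shows that
$\im((\omega-\omega_c)F^\V)\ge0$. The minimum principle on large half disks concludes the proof.
\end{proof}

\section{Resolvent Estimates}\label{sec5}
We now remove the box and again allow $ak=0$. Recall that a holomorphic function $h$ with $\im h\ge0$
on the upper half plane is called a Herglotz function. These functions form a normal family. The
boundary value of $\pi^{-1}\im h$ is a positive measure $\nu$, with
$\nu(\{x\})=\lim_{\varepsilon\searrow0}(-i\varepsilon)\,h(x+i\varepsilon)$. The Nevanlinna
representation gives, for $\rho>0$,
\begin{equation}\label{Herg}
|h(\omega)|\le C\,\frac{(\rho+|\omega|)^2}{\rho\im\omega}\,|h(i\rho)|,\qquad
\nu([-T,T])\le\frac{T^2+\rho^2}\rho\,|h(i\rho)| .
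\end{equation}

Let $S(\omega)$ be the restriction of $L(\omega)^{-1}$ to $k$-modes in $L^2(I\times S^2)$, followed by
restriction to $I\times S^2$. So far it is defined for $|\omega|\ge\rho_k$ and $\im\omega\ne0$.

\begin{Prp}\label{measure}
The operator $S(\omega)$ extends holomorphically to $\C\setminus\R$, with
$S(\bar\omega)=S(\omega)^*$. The distribution
\[ E_f=\frac1{2\pi i}\,\big\la\big(S(\omega+i0)-S(\omega-i0)\big)f,f\big\ra \]
is a signed measure on $\R$. For an absolute constant $d$,
\[ \|S(\omega)\|\le C\,\frac{(1+k+|\omega|)^d}{|\im\omega|},\qquad
|E_f|([-T,T])\le C\,(1+k+T)^d\,\|f\|^2 . \]
If $ak=0$, then $E_f(\{0\})=0$.
\end{Prp}
\begin{proof}
Write $F(\omega)=\la S(\omega)f,f\ra$. First let $ak>0$. Let $\V_j$ be the span of the first $j$
spherical harmonics in $L^2_k(S^2)$. Choose boxes which are large for $\V_j$ and exhaust
$(r_1,\infty)$, and let $f\in L^2(I;\V_{j_0})$ for some $j_0$.

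For $|\omega|\ge\rho_k$ and $\im\omega>0$, the estimate \eqref{LM} holds uniformly for the operators
$L^{\V_j}(\omega)$. Every local weak limit of $L^{\V_j}(\omega)^{-1}f$ thus lies in $\HH$ and solves
$L(\omega)u=f$. By uniqueness, $F^{\V_j}(\omega)\to F(\omega)$ for these $\omega$. By
Proposition~\ref{box} and Vitali's theorem, the two functions
\[ h_l(\omega)=\big(\omega-\tfrac l3k\Omega\big)F(\omega)+iCk^2\|f\|^2,\qquad l=1,2, \]
extend to Herglotz functions. Hence
\[ F=\frac3{k\Omega}\,(h_1-h_2) \]
extends to the upper half plane, and its jump is a measure. The bounds follow from \eqref{Herg} with
$\rho=\rho_k$, because $|F(i\rho_k)|\le C\|f\|^2$ by \eqref{LM}. Polarization and density give the
assertions for $S$ and for all $f$.

If $ak=0$, then $L(\omega)=L_*-\sigma\omega^2$. The spectral theorem for $\sigma^{-1}L_*\ge0$ in
$L^2(\sigma\,dr\,dS)$ gives
\[ F(\omega)=\int_{[0,\infty)}\frac{d\nu(x)}{x^2-\omega^2},\qquad \int d\nu\le C\|f\|^2 . \]
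Since $\int^\infty dr/\Delta<\infty$, every $u\in\HH$ satisfies
$\|u\|^2_{L^2(I\times S^2)}\le C\int\Delta|u_r|^2$. Hence $F(i\varepsilon)\le C\|f\|^2$ for all
$\varepsilon>0$, and so $\int x^{-2}\,d\nu\le C\|f\|^2$. Therefore $F$ is the Cauchy transform of the odd
extension of $d\nu/(2x)$. This measure has total variation at most $C\|f\|^2$ and no atom at zero.
\end{proof}

\begin{Corollary}[mode stability]
If $\im\omega_0>0$ and $\lambda$ is an eigenvalue of $\A_{\omega_0}$, then $w(\omega_0,\lambda)\ne0$.
\end{Corollary}
\begin{proof}
For $ak=0$ this follows from \eqref{semi}. Otherwise let $\Theta$ be a normalized eigenfunction, and
repeat the above limit with the fixed space $\V=\C\Theta$. This shows that the meromorphic Green's
function $g(\omega,\lambda_\Theta(\omega))$ has no poles in the upper half plane. A zero of $w$ at
$\omega_0$ would be such a pole.
\end{proof}

\section{Separation of the Resolvent}\label{sec6}
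By Section~\ref{sec2}, \eqref{lambda} and Proposition~\ref{bound}, we have
$w(\omega,\lambda_n(\omega))\ne0$ for real $\omega\notin\{0,k\Omega\}$. So the functions
$\psi^\pm_{\omega kn}$ are defined. Our goal is to express $E_f$ in terms of them.

We start from the identity
\begin{equation}\label{sep}
Q_n(\omega)\,S(\omega)=S(\omega)\,Q_n(\omega)=g(\omega,\lambda_n(\omega))\,Q_n(\omega)
\qquad\text{for }\omega\in\mathcal U_n,\ \im\omega>0 .
\end{equation}
To prove it, first let $|\omega|\ge\rho_k$. Then $w\ne0$, since $L(\omega)$ is injective on $\HH$. Each
of the three operators produces the solution in $\HH$ of $L(\omega)u=Q_nf$, and so they agree. By the
identity theorem for meromorphic functions, \eqref{sep} holds on the whole connected set
$\mathcal U_n\cap\{\im\omega>0\}$.

The next lemma treats the two thresholds. It makes no distinction between degenerate and
non-degenerate horizons.

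\begin{Lemma}\label{atoms}
The measure $E_f$ has no atom at $0$ or at $k\Omega$.
\end{Lemma}
\begin{proof}
We may assume $ak>0$. Let $\omega=\omega_*+i\varepsilon$ with $\omega_*\in\{0,k\Omega\}$. We claim that
$g(\omega,\lambda_n(\omega))$ stays bounded on $I\times I$ as $\varepsilon\searrow0$. With a normalized
eigenfunction $\Theta$ of $\A_\omega$ we have $P=P_\Theta$, and hence
\[ \im P=2\varepsilon\alpha\,(\omega_*-V_\Theta),\qquad 0\le V_\Theta\le k\Omega . \]

Let $\omega_*=k\Omega$. Then $\im P\ge0$. As $R_-$ decays at the horizon,
\[ \im(\overline{R_-}\,\partial_sR_-)=-\int_{-\infty}^s\im P\,|R_-|^2\,ds\le0 . \]
On the other hand, $R_+$ is continuous at $\omega_*$ and has positive flux there. So $|R_+|$ and
$\im m_+$ are bounded above and below by positive constants on $I$, for small $\varepsilon$. Taking the
imaginary part of
\[ w\,\overline{R_-}/R_+=\overline{R_-}\,\partial_sR_--m_+|R_-|^2 \]
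gives $|R_-/w|\le(|R_+|\im m_+)^{-1}$, which proves the claim. For $\omega_*=0$ we have $\im P\le0$, and
the two ends exchange roles: $\im(\overline{R_+}\,\partial_sR_+)\le0$, whereas $R_-$ is continuous at
$\omega_*$ with $\im m_->0$.

By Proposition~\ref{measure} and its proof, the operators $-i\varepsilon S(\omega_*+i\varepsilon)$ are
bounded and converge weakly to an operator $Z$ with $\la Zf,f\ra=E_f(\{\omega_*\})$. The claim and
\eqref{sep} give $Q_n(\omega_*)Z=0$ for all $n$. Thus $Z=0$.
\end{proof}

\begin{Prp}\label{density}
The measure $E_f$ is absolutely continuous, and
\begin{gather}
E_f=\sum_{n,\pm}\epsilon_\pm\,|\la f,\psi^\pm_{\omega kn}\ra|^2\,d\omega ,\label{Ef}\\
\sum_{n,\pm}\int_{-T}^T|\la f,\psi^\pm_{\omega kn}\ra|^2\,d\omega\le C\,(1+k+T)^d\,\|f\|^2 .\label{abs}
\end{gather}
Moreover, for every $j$ there are constants $C_j$ and $d_j$ such that
\begin{equation}\label{Cj}
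\sum_{n,\pm}\int_{-T}^T\|\psi^\pm_{\omega kn}\|^2_{C^j(I\times S^2)}\,d\omega\le C_j\,(1+k+T)^{d_j}.
\end{equation}
\end{Prp}
\begin{proof}
The boundary values $S(\omega\pm i0)$ are operator-valued distributions of finite order. By
\eqref{Pi} and Cauchy's estimates, $\Pi_l(\omega)f\to f$ in $C^\infty_{\rm loc}(\R)$. Hence $E_f$ is the
distributional limit of the jumps of $(2\pi i)^{-1}\la S(\omega)\Pi_l(\omega)f,f\ra$. Away from $0$ and
$k\Omega$, the right side of \eqref{sep} is continuous up to the real axis. By \eqref{flux}, these jumps
are therefore the partial sums of \eqref{Ef}.

On each of the two intervals outside $[0,k\Omega]$, all summands have the same sign. By monotone
convergence, \eqref{Ef} holds there as an identity of measures, and the corresponding part of \eqref{abs}
is bounded by $|E_f|([-T,T])$. On $(0,k\Omega)$, Proposition~\ref{bound} and Bessel's inequality give
$\sum_{n,\pm}|\la f,\psi^\pm_{\omega kn}\ra|^2\le Ck\|f\|^2$, so that dominated convergence applies.
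Together with Lemma~\ref{atoms}, this proves \eqref{Ef} and \eqref{abs}.

For \eqref{Cj}, choose a compact interval $I_1$ whose interior contains $I$. Let $f_i$ be an orthonormal
basis of $k$-modes consisting of Dirichlet eigenfunctions of $-\partial_r^2-\Delta_{S^2}$ on
$I_1\times S^2$, with eigenvalues $\mu_i$. The sum $\sum_i(1+\mu_i)^{-2}$ is bounded uniformly in $k$.
Applying \eqref{abs} to each $f_i$, we obtain \eqref{Cj} with the $C^j$-norm replaced by
\[ \|\psi\|_{-2}^2=\sum_i(1+\mu_i)^{-2}\,|\la f_i,\psi\ra|^2 . \]
This norm dominates the $H^{-2}$-norms on interior subsets. Each $\psi=\psi^\pm_{\omega kn}$ solves the
elliptic equation
\[ (\partial_r\Delta\partial_r+\Delta_{S^2})\,\psi=\big(2kb\,\omega-\sigma\omega^2-a^2k^2/\Delta\big)\,\psi , \]
which does not involve $n$. Iterating the interior elliptic estimate bounds $\|\psi\|_{C^j(I\times S^2)}$
by a polynomial in $k$ and $|\omega|$ times $\|\psi\|_{-2}$.
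\end{proof}

\section{Contour Deformations}\label{sec7}
For a test function $f$ on space-time, let $\hat f(\omega)=\int e^{i\omega t}f\,dt$. Let $\mathsf Ef$ be the
retarded minus the advanced solution of $\square u=f$. It solves the homogeneous equation and has smooth,
compactly supported Cauchy data.

\begin{Lemma}\label{causal}
With convergence as in Theorem~{\rm\ref{main}(i)},
\begin{equation}\label{Erep}
\mathsf Ef=i\sum_{k,n,\pm}\int_{-\infty}^\infty\epsilon_\pm\,
\la\hat f(\omega),\psi^\pm_{\omega kn}\ra\,\Phi^\pm_{\omega kn}\,d\omega .
\end{equation}
\end{Lemma}
\begin{proof}
Let $I$ contain the radial support of $f$. The $k$-th azimuthal component $\hat f_k(\omega)$ decays in $L^2$
faster than any power of $|k|+|\omega|$, with constants given by seminorms of $f$. Moreover,
\[ |\la\hat f(\omega),\psi\ra|\,\|\psi\|_{C^j(I\times S^2)}
\le C\,\|\hat f_k(\omega)\|\,\|\psi\|^2_{C^j(I\times S^2)}\qquad\text{for }\psi=\psi^\pm_{\omega kn}. \]
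By \eqref{Cj}, the right side of \eqref{Erep} therefore converges as claimed and depends continuously on $f$.
The left side is also continuous in $f$. So it suffices to treat $f=\gamma(t)f_0$ with a $k$-mode $f_0$.

Once the source is switched off, the energy $\int\sigma|u_t|^2+\la L(0)u,u\ra$ is conserved. Adding
$\rho_k^2\int\sigma|u|^2$ and using Gronwall's inequality, we see that the retarded and advanced solutions
grow at most exponentially in $\HH$. Their Fourier--Laplace transforms thus exist for $\pm\im\omega$ large,
and equal $\hat\gamma(\omega)L(\omega)^{-1}f_0$. For a $k$-mode $\phi\in L^2(I\times S^2)$ and large
$\varepsilon>0$ we obtain
\[ \la\mathsf Ef(t),\phi\ra=\frac1{2\pi}\Big(\int_{\R+i\varepsilon}-\int_{\R-i\varepsilon}\Big)
e^{-i\omega t}\,\hat\gamma(\omega)\,\la S(\omega)f_0,\phi\ra\,d\omega . \]
The function $\hat\gamma$ is entire and decays rapidly in horizontal strips. By Proposition~\ref{measure}, we may
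move the contours to any $\varepsilon>0$ and let $\varepsilon\searrow0$. The polarized form of \eqref{Ef} then
gives \eqref{Erep}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The statement on $w$ was proved at the beginning of Section~\ref{sec6}. Choose a smooth function $\chi(t)$ which
vanishes for $t\le0$ and equals $1$ for $t\ge1$, and put $f=\square(\chi\Phi)$. By finite propagation speed, $f$ is
a test function. The retarded and advanced solutions are $\chi\Phi$ and $(\chi-1)\Phi$, so that $\Phi=\mathsf Ef$.
Green's identity gives
\[ i\,\la\hat f(\omega),\psi^\pm_{\omega kn}\ra
=i\int\square(\chi\Phi)\;\overline{\Phi^\pm_{\omega kn}}\;dt\,dr\,dS=\Q(\Phi,\Phi^\pm_{\omega kn}). \]
Thus (i) follows from Lemma~\ref{causal}. The proof of that lemma also shows that
$\sum_{k,n,\pm}\epsilon_\pm c^\pm_{kn}\psi^\pm_{\omega kn}$, multiplied by any power of $\omega$, is in
$L^1(\R;C^j(I\times S^2))$. The Riemann--Lebesgue lemma gives (iii).

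The integral defining $\Q(\Phi,\tilde\Phi)$ extends over a compact set. We may therefore insert \eqref{rep} and obtain
the formula for $\Q$ in (ii). The coefficients lie in $L^2(\R;\ell^2)$ by \eqref{Cj} and the decay of $\hat f$, and they
determine $\Phi$ by (i).

To prove density, let $z=(z^\pm_{kn})\in L^2(\R;\ell^2)$ be orthogonal to the coefficients of all solutions
$\mathsf E(\gamma f_0)$. For each smooth, compactly supported $k$-mode $f_0$ and all $\gamma\in C_0^\infty(\R)$,
\[ \int\hat\gamma(\omega)\,\Big\la f_0,\sum_{n,\pm}z^\pm_{kn}(\omega)\,\psi^\pm_{\omega kn}\Big\ra\,d\omega=0 . \]
By \eqref{Cj}, the inner sum converges in $L^2_{\rm loc}$ for almost every $\omega$, and the scalar product is a locally
integrable, tempered function of $\omega$. So this function vanishes almost everywhere. Letting $f_0$ run through a countable
dense set, we find that $\sum_{n,\pm}z^\pm_{kn}\psi^\pm_{\omega kn}=0$ for almost every $\omega$. The $\Theta_n$ are orthonormal,
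and $R_+$ and $R_-$ are linearly independent. Hence $z=0$.

Consequently, $\Phi\mapsto c$ extends to a unitary map from the completion with respect to $(\cdot,\cdot)$ onto
$L^2(\R;\ell^2)$. Since $\Q$ is conserved, this map turns time translation by $t$ into multiplication by $e^{-i\omega t}$, and
$i\partial_t$ into multiplication by $\omega$. The solutions with smooth, compactly supported data form a dense subspace of the
domain of this operator which is invariant under time translations. Such a subspace is a core~\cite[Section~VIII.4]{RS}. This
completes the proof of (ii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{A} S.~Aretakis, \emph{Decay of axisymmetric solutions of the wave equation on extreme Kerr backgrounds},
J.~Funct.\ Anal.\ 263 (2012) 2770--2831.
\bibitem{BGP} C.~B\"ar, N.~Ginoux, F.~Pf\"affle, \emph{Wave Equations on Lorentzian Manifolds and Quantization}, EMS (2007).
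\bibitem{C} B.~Carter, \emph{Hamilton--Jacobi and Schr\"odinger separable solutions of Einstein's equations},
Commun.\ Math.\ Phys.\ 10 (1968) 280--310.
\bibitem{Ci} D.~Civin, \emph{Quantitative mode stability for the wave equation on the Kerr--Newman spacetime}, arXiv:1405.3620.
\bibitem{DRS1} M.~Dafermos, I.~Rodnianski, Y.~Shlapentokh-Rothman, \emph{Decay for solutions of the wave equation on Kerr
exterior spacetimes III}, Ann.\ of Math.\ 183 (2016) 787--913.
\bibitem{DRS2} M.~Dafermos, I.~Rodnianski, Y.~Shlapentokh-Rothman, \emph{A scattering theory for the wave equation on Kerr
black hole exteriors}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ 51 (2018) 371--486.
\bibitem{FGW} A.J.~Fang, E.~Giorgi, J.~Wan, \emph{Wave decay and horizon instability on strongly charged extremal
Kerr--Newman black holes}, arXiv:2606.29956.
\bibitem{FKSY1} F.~Finster, N.~Kamran, J.~Smoller, S.-T.~Yau, \emph{An integral spectral representation of the propagator for
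the wave equation in the Kerr geometry}, Commun.\ Math.\ Phys.\ 260 (2005) 257--298.
\bibitem{FKSY2} F.~Finster, N.~Kamran, J.~Smoller, S.-T.~Yau, \emph{Decay of solutions of the wave equation in the Kerr geometry},
Commun.\ Math.\ Phys.\ 264 (2006) 465--503; erratum, 280 (2008) 563--573.
\bibitem{FS} F.~Finster, H.~Schmid, \emph{Spectral estimates and non-selfadjoint perturbations of spheroidal wave operators},
J.~Reine Angew.\ Math.\ 601 (2006) 71--107.
\bibitem{G} D.~Gajic, \emph{Azimuthal instabilities on extremal Kerr}, arXiv:2302.06636.
\bibitem{Ha} P.~Hartman, \emph{On differential equations and the function $J_\mu^2+Y_\mu^2$}, Amer.\ J.\ Math.\ 83 (1961) 154--188.
\bibitem{H1} P.~Hintz, \emph{Mode stability for the Klein--Gordon equation on subextremal Kerr--de~Sitter spacetimes},
arXiv:2608.25868.
\bibitem{H2} P.~Hintz, \emph{Nonlinear stability of subextremal Kerr black holes}, arXiv:2606.28253.
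\bibitem{Ho} L.N.~Howard, \emph{Note on a paper of John W.~Miles}, J.~Fluid Mech.\ 10 (1961) 509--512.
\bibitem{K} T.~Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer (1976).
\bibitem{KSZ} R.A.~Konoplya, Z.~Stuchl\'ik, A.~Zhidenko, \emph{Axisymmetric black holes allowing for separation of variables in
the Klein--Gordon and Hamilton--Jacobi equation}, arXiv:1801.07195.
\bibitem{M} G.~Moschidis, \emph{Superradiant instabilities for short-range non-negative potentials on Kerr spacetimes and
applications}, arXiv:1608.02041.
\bibitem{O} F.W.J.~Olver, \emph{Asymptotics and Special Functions}, Academic Press (1974).
\bibitem{PV} O.~Petersen, A.~Vasy, \emph{Dual modes in Kerr spacetimes and the Whiting transform: mode stability revisited},
arXiv:2608.26034.
\bibitem{RS} M.~Reed, B.~Simon, \emph{Methods of Modern Mathematical Physics I}, Academic Press (1980).
\bibitem{SR} Y.~Shlapentokh-Rothman, \emph{Quantitative mode stability for the wave equation on the Kerr spacetime},
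Ann.\ Henri Poincar\'e 16 (2015) 289--345.
\bibitem{Sz} G.~Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., AMS (1975).
\bibitem{T} R.~Teixeira da Costa, \emph{Mode stability for the Teukolsky equation on extremal and subextremal Kerr spacetimes},
Commun.\ Math.\ Phys.\ 378 (2020) 705--781.
\bibitem{W} B.F.~Whiting, \emph{Mode stability of the Kerr black hole}, J.~Math.\ Phys.\ 30 (1989) 1301--1305.
\end{thebibliography}

\end{document}
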